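\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem*{example}{Example}
\theoremstyle{plain}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{theorem}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Eucl}{\textup{Eucl-rk}}
\newcommand{\rk}{\textup{rk}}
\newcommand{\Ric}{\textup{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}

\title[Stability of the rank]{GH-convergence in nonpositive curvature: stability of the rank without diameter bounds}
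\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that higher rank is a Gromov-Hausdorff stable property of closed manifolds of bounded nonpositive curvature, with no assumption on diameter, volume or topology. The only obstruction is the creation of a Euclidean factor. In particular, if all balls of a fixed radius in the universal cover are close enough to balls of an irreducible symmetric space of higher rank, then the manifold is locally symmetric. If they are close enough to balls of a given cocompact product without Euclidean factor, then the universal cover splits.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{rank} $\rk(X)$ of a Hadamard manifold $X$ is the least dimension of the space of parallel Jacobi fields along a geodesic, and $\Eucl(X)$ is the dimension of its Euclidean de Rham factor. We call a sequence of Hadamard $n$-manifolds $X_j$ \emph{admissible} if each $X_j$ covers a closed manifold $M_j$ and all sectional curvatures lie in a fixed interval $[-\kappa,0]$. Nothing is required of the diameter, the volume or the topology of $M_j$. A \emph{limit} of the sequence is any pointed Gromov-Hausdorff limit of a subsequence, with any basepoints. The sequence \emph{converges uniformly} to $Y$ if all its limits are isometric to $Y$. Our main result says that the rank can jump only if the Euclidean factor does.

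\begin{theorem}\label{theo-rank}
Let $X_j$ be an admissible sequence converging uniformly to the universal cover $Y$ of a closed nonpositively curved manifold. Suppose that $Y$ has no Euclidean factor or, more generally, that $\Eucl(X_j)=\Eucl(Y)$ for large $j$. Then
$$\rk(Y)=\lim_{j\to+\infty}\rk(X_j).$$
\end{theorem}

Cavallucci \cite{Cav23} proved that $\Eucl$ is stable along sequences of proper, geodesically complete CAT$(0)$-spaces with lattices of \emph{bounded codiameter}, and suggested that the geometry of such spaces can be read at a fixed scale. Under a diameter bound the groups pass to the limit together with the spaces \cite{CS24}, and one can exploit the fact that the rank depends only on the fundamental group \cite{BE87}. In Theorem \ref{theo-rank} the injectivity radius of $M_j$ may tend to infinity, and then no element of the group is visible at any fixed scale.

By the rank rigidity theorem of Ballmann and Burns-Spatzier \cite{Bal85,BS87}, recently extended to CAT$(0)$-spaces in \cite{CLS26}, higher rank comes only from products and from symmetric spaces. We prove that both structures are stable.

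\begin{theorem}\label{theo-factors}
Let $X_j$ be an admissible sequence. Suppose that every limit has no Euclidean factor and has exactly $k$ irreducible factors.
\begin{itemize}
\item[(i)] For large $j$ the same is true of $X_j$.
\item[(ii)] Suppose also that $X_j$ converges uniformly to $Y=Y_1\times\dots\times Y_k$ and that $\textup{Isom}(Y)$ is cocompact. Then the factors $X_j^i$ of $X_j$ can be numbered so that $X_j^i$ converges uniformly to $Y_i$. If $Y_i$ is symmetric of rank at least two, then $X_j^i$ is homothetic to $Y_i$ for large $j$.
\end{itemize}
\end{theorem}

This reduces to the next two statements.

\begin{theorem}\label{theo-splitting}
Let $X_j$ be an admissible sequence no limit of which has a Euclidean factor. Let $P_j$ be smooth fields of orthogonal projections of $TM_j$ whose covariant derivatives tend to zero uniformly. Then for large $j$ there are parallel fields of orthogonal projections $P_j'$ with $\Vert P_j-P'_j\Vert_\infty\to0$.
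\end{theorem}

\begin{theorem}\label{theo-symmetric}
Let $X_j$ be an admissible sequence converging uniformly to an irreducible symmetric space $Y$ of rank at least two. Then $X_j$ is homothetic to $Y$ for large $j$.
\end{theorem}

The splitting theorem of Gromoll-Wolf and Lawson-Yau \cite{GW71,LY72} and Gromov's rigidity theorem \cite{BGS85} reach the same conclusions from hypotheses on the fundamental group. Min-Oo and Ruh \cite{MR81} start from a local hypothesis, in the non-compact case, and obtain a diffeomorphism with a locally symmetric space, but their constant depends on the diameter. Whether such dependence can be removed is a theme of \cite{Gro92}. For real hyperbolic space it cannot, by Gromov and Thurston \cite{GT87}.

Both the assumption on the Euclidean factor and the existence of closed quotients are needed.

\begin{example}
Rescalings of $\mathbb{H}^n$ form an admissible sequence of rank one converging uniformly to $\R^n$.

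Next let $\alpha_1,\alpha_2$ be independent unit linear forms on $\R^2$ with $\delta=\la\alpha_1,\alpha_2\ra>0$. The metric $|dt|^2+e^{2\alpha_1(t)}dx_1^2+e^{2\alpha_2(t)}dx_2^2$ on $\R^2\times\R^2$ is homogeneous and nonpositively curved. It is irreducible, because the image of its curvature operator generates $\mathfrak{so}(4)$. As $\delta\to0$ it converges to $\mathbb{H}^2\times\mathbb{H}^2$. So no purely local argument can prove Theorem \ref{theo-factors}.
\end{example}

Theorems \ref{theo-splitting} and \ref{theo-symmetric} have a common proof. We transplant the holonomy structure of the limits to $M_j$, where it has a small torsion $\xi_j$, and we suppose $a_j=\Vert\xi_j\Vert_{L^2}>0$. The curvature of the planes that ought to be flat has a sign, and its mean is a divergence up to quadratic terms. Hence it has size $a_j^2$ rather than $a_j$. This gives enough compactness to form a nonzero limit of $\xi_j/a_j$ in a Hilbert space, and a linear equation for that limit. From the equation we construct a first integral of the geodesic flow of $M_j$ with error $o(a_j)$. Pestov's identity then gives $a_j=o(a_j)$.

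Several ingredients have classical models. The first-order vanishing of a signed curvature on flat planes goes back to Berger \cite{Ber66}. The divergence formula is of the kind studied in \cite{Wal90,BH01}. Lemma \ref{lemma-cocycle} is an elementary instance of the cocycle rigidity phenomenon of Katok and Spatzier \cite{KS94}.

Finally, we record what the results say at a fixed scale.

\begin{theorem}\label{theo-scale}
Let $M$ be a closed $n$-manifold with $\sec\le0$ and universal cover $X$.
\begin{itemize}
\item[(i)] Let $Y$ be a Hadamard $n$-manifold with cocompact isometry group and no Euclidean factor. There is $\varepsilon=\varepsilon(Y,\kappa)>0$ with the following property. Suppose that $\sec\ge-\kappa$ and that every ball of radius $1/\varepsilon$ in $X$ is $\varepsilon$-close, in the pointed Gromov-Hausdorff distance, to a ball of the same radius in $Y$. Then the de Rham factors of $X$ and $Y$ correspond bijectively, with equal dimensions, and the symmetric factors of higher rank correspond by homotheties.
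\item[(ii)] Let $Y$ be an irreducible symmetric space of non-compact type and rank at least two. There is $\varepsilon=\varepsilon(Y)>0$ such that, if at each point the curvature tensor of $M$ is $\varepsilon$-close to that of $Y$ in some orthonormal frame, then $X$ is homothetic to $Y$.
\item[(iii)] For $c>0$ there is $\varepsilon=\varepsilon(n,c)>0$ such that, if $\sec\ge-1$, $\Ric\le-c$ and $M$ has a smooth field of orthogonal projections $P\neq0,\textup{id}$ with covariant derivative of norm at most $\varepsilon$, then $X$ is a nontrivial Riemannian product.
\end{itemize}
\end{theorem}

The constants come from compactness and are not explicit. The proofs use the lower curvature bound, and we do not treat singular CAT$(0)$-spaces.

\section{Notation and recalls}

We rescale so that $\kappa=1$. Constants $C$ and symbols $O(\cdot)$ are independent of $j$. Balls are always taken in $X_j$. Unmarked norms and scalar products of sections are those of $L^2(M_j)$.

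\subsection{Limits and de Rham factors}\label{subsec-limits}
The $X_j$ have bounded curvature and infinite injectivity radius. So they have harmonic charts of uniform size in which the metric is bounded in $W^{2,p}$, for every $p<\infty$. The limits are CAT$(0)$-manifolds with metrics of the same regularity, the convergence is $C^{1,\alpha}$ on compact sets, and the pointed limits form a compact family \cite[Chapter 11]{Pet16}. Local elliptic estimates on $X_j$ therefore have uniform constants. Volumes of $r$-balls are bounded above and below, so for $f\geq 0$ on $M_j$
\begin{equation}\label{eq-fubini}
C_r^{-1}\int_{M_j}f\le\int_{M_j}\Big(\int_{B(x,r)}f\Big)dx\le C_r\int_{M_j}f .
\end{equation}
This turns local integral estimates into global ones.

On a limit, metric splittings correspond to parallel orthogonal splittings of the tangent bundle. Indeed a metric factor has two-sided curvature bounds, so it is a manifold of the same regularity \cite{BN93}, and products of harmonic charts are harmonic. Conversely a parallel projection $P$ is $C^1$, its image and kernel are integrable, and $g(P\cdot,P\cdot)$ has zero Lie derivative along $C^1$ sections of $\ker P$. With the same fact for $\textup{id}-P$ this gives a local product structure, which globalizes as usual. In the absence of a Euclidean factor every parallel subbundle is a sum of de Rham factors.

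We need the following form of Eberlein's structure theory.

\begin{prop}[\cite{Ebe82a,Ebe82b,Ebe83}, see also \cite{BE87}]\label{prop-eberlein}
Let $\R^e\times X^1\times\dots\times X^k$ be the de Rham decomposition of the universal cover of a closed nonpositively curved manifold. Then $X^1\times\dots\times X^k$ covers a closed manifold, and each $X^i$ is symmetric or covers a closed manifold.
\end{prop}

Canonical parallel tensors of the limits can be transplanted to $M_j$. We write $\nabla^g$ for the Levi-Civita connection.

\begin{lemma}\label{lemma-gluing}
Let $X_j$ be admissible, and assume one of the following.
\begin{itemize}
\item[(a)] All limits are isometric to one symmetric space. For a limit $Y$ let $t_Y$ be its curvature tensor.
\item[(b)] Every limit $Y$ has no Euclidean factor and has exactly $k$ irreducible factors, with projections $P_1,\dots,P_k$. Let $t_Y=\sum P_i\otimes P_i$.
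\end{itemize}
Then for large $j$ there is a smooth tensor field $t_j$ on $M_j$, pointwise linearly isometric to a value of some $t_Y$, such that $\Vert\nabla^gt_j\Vert_\infty\to0$ and $t_j$ converges to $t_Y$ on every limit $Y$.
\end{lemma}

\begin{proof}
By compactness, around each $x\in X_j$ a ball of radius tending to infinity is $C^1$-close to a ball in some limit, with an error tending to zero uniformly in $x$. Pushing forward $t_Y$ and smoothing, we get a tensor $t^x$ on $B(x,3)$ with $\nabla^gt^x\to0$ uniformly.

If $(X_j,x_j)$ converges to a limit $Y'$, then $t^{x_j}\to t_{Y'}$. In case (a) this holds because the approximating maps subconverge in $C^1$ to an isometry. In case (b) the $k$ projections subconverge to a parallel splitting of $TY'$ into $k$ nonzero summands, which must be the de Rham splitting. Consequently $t^x-t^{x'}\to0$ uniformly where both are defined.

Take a locally finite, deck-invariant Borel partition $\{U_i\}$ of $X_j$ into sets of diameter at most one that project injectively to $M_j$. Choose $x_i\in U_i$ and $t^{x_i}$ equivariantly. For a bump function $\chi\geq 0$ supported in $[0,1)$ and equal to $1$ near $0$, put
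$$\rho_i(y)=\int_{U_i}\chi(d(y,z))\,dz\Big/\int_{X_j}\chi(d(y,z))\,dz .$$
Then $\sum\rho_i=1$ and $\sum|d\rho_i|\le C$. So $\sum\rho_it^{x_i}$ descends to $M_j$ and its covariant derivative tends to zero. Its values are uniformly close to one of finitely many $O(n)$-orbits, the same at all points by connectedness. The nearest point projection to that orbit gives $t_j$.
\end{proof}

\subsection{Structure groups and flat pairs}
Let $V=\R^n$, identified with its dual, and let $H<O(n)$ be the stabilizer of a tensor $t_0$. Two cases will occur.
\begin{itemize}
\item[(P)] $V=T_1\oplus T_2$ with $\dim T_i\ge2$, $t_0$ is the projection to $T_1$ and $H=O(T_1)\times O(T_2)$.
\item[(S)] $t_0=R_0$ is the curvature tensor of an irreducible symmetric space $Y$ of non-compact type and rank at least two. Then $H$ is the isotropy group, $\fg=\fh\oplus V$ is the Cartan decomposition of a simple Lie algebra, and $R_0(a,b)c=-[[a,b],c]$.
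\end{itemize}
Write $\Lambda^2V=\mathfrak{so}(n)=\fh\oplus\fm$ orthogonally. An orthonormal pair $(v,w)$ is \emph{flat} if $v\wedge w\in\fm$. In case (P) this means that its plane is spanned by a vector of $T_1$ and one of $T_2$. In case (S) it means $[v,w]=0$.

\begin{lemma}\label{lemma-algebra}
The bivectors of flat pairs span $\fm$. The $H^\circ$-translates of the plane of any flat pair span $V$. In case \textup{(S)} neither $\fm$ nor $V\otimes\fm$ contains a nonzero $\fh$-invariant vector.
\end{lemma}

\begin{proof}
Case (P) is clear. In case (S) the second assertion is irreducibility. The orthogonal complement of the flat bivectors is
$$\fh'=\{S:Sv\in\fh v\text{ for all }v\}.$$
It is the Lie algebra of the compact group $H'$ of orthogonal maps preserving every $H^\circ$-orbit. Thus $(V,R_0,H'^\circ)$ is an irreducible holonomy system which is not transitive on the sphere. By Simons' theorem \cite{Sim62} such a system is symmetric, that is, $H'^\circ$ fixes $R_0$. Hence $\fh'=\fh$.

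The last assertion follows from a computation of Kostant \cite{Kos65}. Let $Z_i$ be an orthonormal basis of $\fh$ for minus the Killing form of $\fg$. The Casimir operator $-\sum Z_i^2$ acts on $V$ as a scalar $c>0$. It sends $v\wedge w$ to $2c\,v\wedge w-2\sum Z_iv\wedge Z_iw$, and by the Jacobi identity the last sum is a multiple of $[v,w]$. So it acts on $\fm$ as $2c$, which differs from $0$ and from $c$.
\end{proof}

An \emph{$H$-structure} on $M$ is a smooth tensor field $t$ equal to $t_0$ in some orthonormal frame at each point. These frames form a principal $H$-bundle $Q$. We split
$$\nabla^g=\nabla+\xi,$$
where $\nabla$ is a connection on $Q$ and $\xi$, the \emph{torsion} of the structure, is an $\fm$-valued one-form. We have $\nabla^gt=\xi\cdot t$, so $|\xi|$ is comparable to $|\nabla^gt|$.

All $H$-modules will be finite-dimensional and orthogonal, and a module and its associated bundle have the same name. They are differentiated with $\nabla$, for which equivariant linear maps are parallel. Put $d\xi(u,v)=(\nabla_u\xi)(v)-(\nabla_v\xi)(u)$. Splitting the values of the Riemann tensor along $\fh\oplus\fm$ gives
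\begin{equation}\label{eq-curvature}
R_\fm=d\xi+O(|\xi|^2),\qquad R_\fh=R^\nabla+O(|\xi|^2).
\end{equation}
The formal adjoint of $\nabla$ is $\nabla^*=-\operatorname{tr}\nabla+O(|\xi|)$. We set $\Delta=\nabla^*\nabla$.

\subsection{The Pestov identity}
Let $M$ be closed, let $\mathcal{X}$ be the geodesic vector field on the unit tangent bundle $SM$, and let $\nabla^{\rm v}$ be the vertical gradient. For smooth $u$ on $SM$,
$$\Vert\nabla^{\rm v}\mathcal{X}u\Vert^2=\Vert\mathcal{X}\nabla^{\rm v}u\Vert^2-\la\mathcal R\nabla^{\rm v}u,\nabla^{\rm v}u\ra+(n-1)\Vert\mathcal{X}u\Vert^2,$$
where $\mathcal R$ is the Jacobi operator. Moreover $\nabla^{\rm v}\mathcal{X}u-\mathcal{X}\nabla^{\rm v}u$ is the part of the horizontal gradient orthogonal to the flow \cite[Section 2]{PSU15}. If $\sec\le0$, the full horizontal gradient therefore satisfies
\begin{equation}\label{eq-pestov}
\Vert\nabla^{\rm h}u\Vert\le3\Vert\nabla^{\rm v}\mathcal{X}u\Vert .
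\end{equation}

\section{The linearized torsion}

If the torsions of $H$-structures $t_j$ on $M_j$ tend to zero uniformly, then the $t_j$ subconverge on each limit to a parallel $H$-structure. From now on limits carry such a structure.

\begin{defin}
We are in the \emph{almost parallel setting} if $X_j$ is admissible, the $M_j$ have $H$-structures of type (P) or (S) with $\varepsilon_j:=\Vert\xi_j\Vert_\infty\to0$, and on no limit does $\fm$ have a nonzero parallel section.
\end{defin}

We work in this setting throughout the section, and often omit the index $j$.

\subsection{Choice of gauge}

\begin{prop}\label{prop-gauge}
For large $j$ there are $H$-structures $t_j'$ such that $\Vert t_j'-t_j\Vert_\infty\to0$, whose torsions tend to zero uniformly and are coclosed for their own connections.
\end{prop}

\begin{proof}
Fix $p>2n$. Let $|F|_q=\sup_x\Vert F\Vert_{L^q(B(x,1))}$ and $|S|_*=\Vert S\Vert_\infty+|\nabla S|_p$. We claim that, for large $j$ and sections $S$ of $\fm$,
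\begin{equation}\label{eq-linear}
\Delta S=\nabla^*F+G\quad\Longrightarrow\quad|S|_*\le C(|F|_p+|G|_{p/2}).
\end{equation}
Local $W^{1,p}$ estimates give this with an additional term $C\Vert S\Vert_\infty$. So if the claim fails, there are $S_j$ with $\Vert S_j\Vert_\infty=|S_j(x_j)|=1$ whose data $F_j,G_j$ tend to zero. On a limit based at $x_j$ we get a weak solution of $\Delta S=0$ whose norm attains its maximum $1$. The function $|S|^2$ is subharmonic, with Laplacian $2|\nabla S|^2$. By the maximum principle $S$ is parallel, which is excluded. This proves \eqref{eq-linear}. In particular $\Delta$ is invertible on the closed manifold $M_j$.

We look for $t'=e^S\cdot t$. Write $e^{-S}\nabla^ge^S=\nabla+\alpha$. Then $\alpha=\xi+\nabla S+N$, where $N$ is linear in $(\xi,\nabla S)$, with coefficients that are smooth in $S$ and vanish at $S=0$. After conjugation by $e^S$, the connection of $t'$ is $\nabla+N_\fh$ and its torsion is $\alpha_\fm$. The equation to solve is thus
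$$\Delta S=-\nabla^*(\xi+N_\fm)+\sum_i[N_\fh(e_i),\alpha_\fm(e_i)].$$
By \eqref{eq-linear} and the contraction principle it has a solution with $|S|_*\le C\varepsilon_j$.

Since the new torsion $\xi'$ is coclosed, $(\nabla^g)^*\nabla^gt'=-\sum\xi'(e_i)\cdot\xi'(e_i)\cdot t'$. So $t'$ is smooth, and it is uniformly bounded in $W^{2,p/2}$ in harmonic charts. Hence $\xi'$ is uniformly H\"older. As $|\xi'|_p\to0$, it tends to zero uniformly.
\end{proof}

We replace $t_j$ by $t'_j$. The limits do not change, and now
\begin{equation}\label{eq-coclosed}
\nabla^*\xi_j=0.
\end{equation}
Our goal is to show that $a_j:=\Vert\xi_j\Vert$ vanishes for large $j$.

\subsection{Consequences of the sign of the curvature}
Let $k_j(x)\in[0,1]$ be the maximum of $|\sec(v,w)|$ over the flat pairs at $x$.

\begin{prop}\label{prop-estimates}
For large $j$:
\begin{itemize}
\item[(i)] $\int_{M_j}k_j\le Ca_j^2$, and $\int_{B(x,1)}k_j\le C\varepsilon_j$ for every $x$;
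\item[(ii)] $\Vert\nabla\xi_j\Vert\le Ca_j$;
\item[(iii)] $\int_{M_j}k_j|\varphi|\le C\varepsilon_j^{1/n}a_j(\Vert\varphi\Vert+\Vert\nabla\varphi\Vert)$ for every section $\varphi$ of a module.
\end{itemize}
\end{prop}

\begin{proof}
(i) Fix an $H$-invariant probability measure of full support on the flat pairs. On these pairs the sectional curvature belongs to a fixed finite-dimensional space of continuous functions, where all norms are equivalent. Since $\sec\le0$, it follows that $k$ is at most $C$ times the mean of $-\sec$.

On a flat pair only $R_\fm$ contributes to $\sec$. By \eqref{eq-curvature} the mean equals $\ell(\nabla\xi)+O(|\xi|^2)$, for an invariant linear form $\ell$ on $V\otimes V\otimes\fm$. Regarded as a map $V\otimes\fm\to V$, the form $\ell$ sends $\xi$ to a vector field $W$ with $\ell(\nabla\xi)=\operatorname{tr}\nabla W$. Therefore
$$k\le C\dv W+C'|\xi|^2,\qquad|W|\le C'|\xi| .$$
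Integrate over $M_j$ for the first bound, and against a cutoff function on $X_j$ for the second.

(ii) The form $\la R(\cdot,v)v,\cdot\ra$ is semidefinite. So for a flat pair $(v,w)$ and a unit vector $u$, Cauchy-Schwarz gives $|\la R(u,v)v,w\ra|^2\le k$. By (i) and \eqref{eq-curvature} the operator
$$(\mathcal{D}\xi)(u,v,w)=\la d\xi(u,v)v,w\ra,\qquad u\in V,\ (v,w)\text{ flat},$$
satisfies $\Vert\mathcal{D}\xi\Vert\le Ca$.

We check that $(\mathcal{D},\nabla^*)$ has injective symbol. Suppose $\eta\in V\otimes\fm$ lies in the kernel at $\zeta\ne0$. Then $\eta(\zeta)=0$ and
$$\la\zeta,u\ra\la\eta(v)v,w\ra=\la\zeta,v\ra\la\eta(u)v,w\ra .$$
Taking $u=\zeta$ gives $\la\eta(v)v,w\ra=0$. Hence every $\eta(u)$ is orthogonal to the bivector of every flat plane not perpendicular to $\zeta$. By Lemma \ref{lemma-algebra} and analyticity, such planes are dense in each $H^\circ$-orbit of flat planes. By the same lemma $\eta=0$.

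On balls of uniform size there are sections of $Q$ with bounded derivatives in harmonic charts. In these frames the leading coefficients of $(\mathcal D,\nabla^*)$ are uniformly Lipschitz and the others are bounded. The local elliptic estimate and \eqref{eq-fubini} give $\Vert\nabla\xi\Vert\le C(\Vert\mathcal{D}\xi\Vert+\Vert\nabla^*\xi\Vert+\Vert\xi\Vert)\le Ca$.

(iii) On a unit ball $B$, the H\"older and Sobolev inequalities and $k\le1$ give
$$\int_Bk|\varphi|\le C\Big(\int_Bk\Big)^{\frac12+\frac1n}\Vert\varphi\Vert_{H^1(B)}\le C\varepsilon^{\frac1n}\Big(\int_Bk\Big)^{\frac12}\Vert\varphi\Vert_{H^1(B)} .$$
Now integrate over the center, using \eqref{eq-fubini}, Cauchy-Schwarz and (i).
\end{proof}

\subsection{The limit Hilbert spaces}
The mass of $\xi_j$ may be spread over a huge manifold, so we take a limit of the whole space of sections. Fix a non-principal ultrafilter $\omega$. For a module $E$, the $L^2$-bounded sequences of smooth sections $u_j$ of $E$ over $M_j$, modulo those with $\lim_\omega\Vert u_j\Vert=0$, form a Hilbert space, the ultraproduct. A sequence is \emph{$H^m$-bounded} if $u_j,\dots,\nabla^mu_j$ are $L^2$-bounded. Let $\HH(E)$ be the closure of the classes of $H^1$-bounded sequences.

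Let $D$ be $\nabla$ followed by an equivariant map $V\otimes E\to F$. For $u=[u_j]\in\HH(E)$ and $f\in\HH(F)$ we write $Du=f$ if
$$\lim_\omega\la u_j,D^*\varphi_j\ra=\la f,[\varphi_j]\ra\quad\text{for all $H^1$-bounded }\varphi_j.$$
This defines a closed operator. We call $u$ \emph{differentiable} if $\nabla u$ exists. If $u_j$ is $H^1$-bounded, then $Du$ is the orthogonal projection of $[Du_j]$ to $\HH(F)$. If $u_j$ is $H^2$-bounded, then $Du=[Du_j]$.

\begin{lemma}\label{lemma-smoothing}
Let $J_\tau=(1+\tau\Delta)^{-1}$, $0<\tau\le1$, and let $u=[u_j]\in\HH(E)$. Then $J_\tau u_j$ is $H^2$-bounded, and its class $J_\tau u$ tends to $u$ as $\tau\to0$. If $Du=f$, then $DJ_\tau u\to f$.
\end{lemma}

\begin{proof}
The spectral theorem on $M_j$ gives
$$\Vert J_\tau\Vert\le1,\quad\Vert\nabla J_\tau\Vert\le\tau^{-1/2},\quad\Vert\Delta J_\tau\Vert\le\tau^{-1},\quad\Vert J_\tau w-w\Vert\le\tau^{1/2}\Vert\nabla w\Vert .$$
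So $J_\tau u\to u$, by density. For sections $w$ of $E$ and $\varphi$ of $V\otimes E$, the Ricci identity and two integrations by parts give
\begin{equation}\label{eq-weitz}
\begin{aligned}
\la\nabla^2w,\nabla\varphi\ra-\la\Delta w,\nabla^*\varphi\ra={}&\la R^\nabla*w,\nabla\varphi\ra+\la R^\nabla*\nabla w,\varphi\ra\\
&+O(\varepsilon_j)\big(\Vert\nabla w\Vert\Vert\nabla\varphi\Vert+\Vert\Delta w\Vert\Vert\varphi\Vert\big),
\end{aligned}
\end{equation}
where the stars are fixed contractions. The curvature $R^\nabla$ is bounded by \eqref{eq-curvature}. Taking $\varphi=\nabla w$ bounds $\Vert\nabla^2w\Vert$ by $C(\Vert\Delta w\Vert+\Vert w\Vert)$, which proves $H^2$-boundedness.

For $w=J_\tau u_j$ and $\varphi=J_\tau\psi$, the left side of \eqref{eq-weitz} is $\tau^{-1}\la\nabla J_\tau u_j-J_\tau\nabla u_j,\psi\ra$. Hence
$$\Vert DJ_\tau u_j-J_\tau Du_j\Vert\le C(\tau^{1/2}+\varepsilon_j)\Vert u_j\Vert.$$
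Testing $Du=f$ against $J_\tau\psi_j$, for bounded $\psi_j$, shows that $[J_\tau Du_j]=J_\tau f$. The last assertion follows.
\end{proof}

Suppose now that $a_j>0$ for infinitely many $j$, and pass to that subsequence. By Proposition \ref{prop-estimates}(ii),
$$\xi:=[\xi_j/a_j]$$
is a differentiable element of $\HH(V\otimes\fm)$ \emph{of norm one}. In each of the next two sections we will contradict this, using the following two properties.

For $S\in\mathfrak{so}(n)$ and a function $f$ on the unit sphere put $(S\cdot f)(v)=-df_v(Sv)$. For a linear map $\eta$ from $V$ to functions on the sphere put $(s\eta)(v)=\eta(v)(v)$.

\begin{prop}\label{prop-limit}
${}$
\begin{itemize}
\item[(a)] The function $(v,w,w')\mapsto\la d\xi(w,v)v,w'\ra$, defined on triples such that $(v,w)$ and $(v,w')$ are flat, is zero.
\item[(b)] Let $f_0\in C^\infty(S^{n-1})$ be $H$-invariant, and let $E\subset C^\infty(S^{n-1})$ be a module containing $\fm\cdot f_0$. There is $C$ such that all differentiable $f\in\HH(E)$ satisfy
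$$\Vert\xi\cdot f_0\Vert\le C\Vert s(\nabla f+\xi\cdot f_0)\Vert .$$
\end{itemize}
\end{prop}

\begin{proof}
(a) This is an equation $D\xi=0$ of the type defined above. On $M_j$ we have $|\la R(w,v)v,w'\ra|\le k_j$ by Cauchy-Schwarz, so $|D\xi_j|\le C(k_j+\varepsilon_j|\xi_j|)$. By Proposition \ref{prop-estimates}(iii), $\la D\xi_j,\varphi_j\ra=o(a_j)$ for all $H^1$-bounded $\varphi_j$.

(b) By Lemma \ref{lemma-smoothing} we may assume $f=[f_j]$ with $f_j$ $H^2$-bounded. Through the $H$-structure, $u_j=f_0+a_jf_j$ is a smooth function on $SM_j$. Its horizontal derivative is
$$\nabla^{\rm h}u_j=\xi_j\cdot f_0+a_j\nabla f_j+a_j\,\xi_j\cdot f_j,$$
and $\mathcal{X}u_j=s(\nabla^{\rm h}u_j)$. The last term has norm $O(\varepsilon_ja_j)$. On each fiber $\mathcal{X}u_j$ lies in a fixed finite-dimensional space, so $\Vert\nabla^{\rm v}\mathcal{X}u_j\Vert\le C\Vert\mathcal{X}u_j\Vert$. Dividing \eqref{eq-pestov} by $a_j$ and passing to the limit, we obtain
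$$\Vert\nabla f+\xi\cdot f_0\Vert\le C\Vert s(\nabla f+\xi\cdot f_0)\Vert.$$
The two summands on the left are orthogonal, by \eqref{eq-coclosed}.
\end{proof}

\section{The proof of Theorem \ref{theo-splitting}}

We may assume that the rank of $P_j$ is constant and different from $0$ and $n$. Each limit then splits as $Y_1\times Y_2$, and neither factor has a nonzero parallel vector field. So both factors have dimension at least two, and $\fm\cong T_1\otimes T_2$ has no nonzero parallel section. We are in the almost parallel setting of type (P), and we apply Proposition \ref{prop-gauge}.

Let $E^{r,s}=S^rT_1\otimes S^sT_2$, with the tensor norm. We view its elements as polynomials in $(x,y)\in T_1\oplus T_2$. Let $\nabla_i$ be the derivative in the directions of $T_i$, and let $D_i$ be its symmetrization. Thus $D_1=\nabla_x$ and $D_2=\nabla_y$ on polynomials. In the limit $D_i^*$ is minus the partial divergence $\dv_i$.

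We begin with a remark on curvature. Call a component of $R^\nabla$ \emph{mixed} if its four indices do not all lie in the same $T_i$. By \eqref{eq-curvature}, pair symmetry and the first Bianchi identity, a mixed component is linear in $\nabla\xi_j$ up to $O(\varepsilon_j^2)$. One integration by parts gives
\begin{equation}\label{eq-mixed}
\la R^\nabla_{\rm mixed}*u_j,\varphi_j\ra\to0\qquad\text{for $H^1$-bounded }u_j,\varphi_j .
\end{equation}
With the Ricci identity and Lemma \ref{lemma-smoothing}, this shows that for every differentiable $U\in\HH(E^{1,1})$ the pair $(A,B)=(D_1U,D_2U)$ solves $D_2A-D_1B=0$. We will prove the converse.

\begin{lemma}\label{lemma-korn}
There is $C$ such that $\Vert W\Vert+\Vert\nabla_2W\Vert\le C\Vert D_2W\Vert$ for all differentiable $W\in\HH(E^{r,1})$. The same holds for $\nabla_1$ and $D_1$ on $E^{1,s}$.
\end{lemma}

\begin{proof}
We may assume $W=[W_j]$ with $W_j$ $H^2$-bounded. Bochner's integration by parts in the directions of $T_2$, together with \eqref{eq-mixed}, gives
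$$2\Vert D_2W_j\Vert^2=\Vert\nabla_2W_j\Vert^2+\Vert\dv_2W_j\Vert^2-\int\Ric_2(W_j,W_j)+o(1).$$
Here $\Ric_2$ is the trace of the curvature over $T_2$, which is nonpositive. So $\Vert\nabla_2W\Vert^2\le2\Vert D_2W\Vert^2$.

The pointed factors $Y_2$ of the limits form a compact family without nonzero parallel vector fields. So there is $\rho$ such that none of their $\rho$-balls has such a field. By Rellich's theorem there is then $C_0$ such that $\int|Z|^2\le C_0\int|\nabla Z|^2$ for all vector fields $Z$ on these balls. The bundle $T_1$ is trivial along the slices $\{y_1\}\times Y_2$. Hence, by Fubini, sections $Z$ of $E^{r,1}$ on any limit satisfy
$$\int_{B(y,\rho)}|Z|^2\le C_0\int_{B(y,2\rho)}|\nabla_2Z|^2.$$
It follows that for each $\delta>0$, for large $j$, all $x\in X_j$ and all sections $Z$,
$$\int_{B(x,\rho)}|Z|^2\le C_0\int_{B(x,2\rho)}|\nabla_2Z|^2+\delta\int_{B(x,3\rho)}(|Z|^2+|\nabla Z|^2).$$
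Otherwise we could normalize the last integral to one, and a weak limit would violate the previous inequality. We integrate over $x$ with $Z=W_j$, pass to the limit in $j$, and then let $\delta\to0$. This gives $\Vert W\Vert\le C\Vert\nabla_2W\Vert$.
\end{proof}

\begin{lemma}\label{lemma-exact}
Let $A\in\HH(E^{2,1})$ and $B\in\HH(E^{1,2})$ solve $D_2A-D_1B=0$. Then $(A,B)=(D_1U,D_2U)$ for a differentiable $U\in\HH(E^{1,1})$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma-korn} we have $\Vert U\Vert+\Vert\nabla U\Vert\le C\Vert(D_1U,D_2U)\Vert$, so the pairs $(D_1U,D_2U)$ form a closed subspace. After subtracting the projection of $(A,B)$ to it, we may assume that also $D_1^*A+D_2^*B=0$. We must show that $A$ and $B$ vanish.

Let $A',B'$ have $H^2$-bounded representatives. Two integrations by parts and \eqref{eq-mixed} give $\la D_2A',D_1B'\ra=\la D_1^*A',D_2^*B'\ra$. Therefore
\begin{align*}
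\Vert D_2A'-D_1B'\Vert^2+\Vert D_1^*A'+D_2^*B'\Vert^2&\ge\Vert D_2A'\Vert^2+\Vert D_1B'\Vert^2\\
&\ge C^{-1}(\Vert A'\Vert^2+\Vert B'\Vert^2).
\end{align*}
Take $(A',B')=J_\tau(A,B)$. By Lemma \ref{lemma-smoothing} the left side tends to zero with $\tau$, while $(A',B')\to(A,B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-splitting}]
It suffices to show that $a_j=0$ for large $j$. If not, form the unit vector $\xi$ and put
$$A=\la\xi(x)x,y\ra,\qquad B=\la\xi(y)x,y\ra .$$
Proposition \ref{prop-limit}(a) gives $D_2A-D_1B=\la d\xi(y,x)x,y\ra=0$. Let $U$ be as in Lemma \ref{lemma-exact}. For $f_0(x+y)=|x|^2$ and $S\in\fm$ we have $S\cdot f_0=2\la Sx,y\ra$. So
$$s(\xi\cdot f_0)=2(A+B)=s(\nabla(2U)).$$
Proposition \ref{prop-limit}(b), with $E=E^{1,1}$ and $f=-2U$, gives $\xi\cdot f_0=0$. Hence $\xi=0$, a contradiction.
\end{proof}

\section{The proof of Theorem \ref{theo-symmetric}}

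By Lemmas \ref{lemma-gluing}(a) and \ref{lemma-algebra} we are in the almost parallel setting of type (S), and we apply Proposition \ref{prop-gauge}. In charts where the metrics converge in $C^1$ to that of $Y$, the difference between the Riemann tensor of $M_j$ and $t_j$ is a sum of uniformly small terms and of derivatives of such terms. Integrating by parts locally and using \eqref{eq-fubini}, we get
\begin{equation}\label{eq-weakcurv}
\la(R^\nabla-R_0)*u_j,\varphi_j\ra\to0\qquad\text{for $H^1$-bounded }u_j,\varphi_j .
\end{equation}
So calculus in the spaces $\HH(E)$ follows the same rules as on $Y$. We need two forms of this fact.

\begin{lemma}\label{lemma-casimir}
If $u\in\HH(E)$ is differentiable and $Du=0$, then $u$ is a limit of four times differentiable solutions of the same equation.
\end{lemma}

\begin{proof}
On $Y$ the Casimir element of $\fg$ acts on sections of $E$ as a multiple of $\Box=\Delta+c_E$, where $c_E$ is a fixed multiple of the Casimir operator of $\fh$ on $E$. It commutes with $\nabla$. Define $\Box$ on $M_j$ by the same formula.

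Let $w_j,\varphi_j$ be $H^2$-bounded. By \eqref{eq-weakcurv} we can replace $R^\nabla$ by the parallel tensor $R_0$ in \eqref{eq-weitz}. After one more integration by parts the right side becomes $\la q\nabla w_j,\varphi_j\ra+o(1)$, for an endomorphism $q$ of $V\otimes E$. The same computation holds on $Y$, where $\Box\nabla=\nabla\Box$ shows that $q=1\otimes c_E-c_{V\otimes E}$. Hence
$$\la\nabla w_j,\Box\varphi_j\ra-\la\Box w_j,\nabla^*\varphi_j\ra\to0.$$

For small $\tau$ put $J'_\tau=(1+\tau\Box)^{-1}$. As in Lemma \ref{lemma-smoothing}, these operators take values in the differentiable elements and tend strongly to the identity. By the last formula they commute with $\nabla$ on differentiable elements. They also commute with equivariant maps. So the elements $(J'_\tau)^4u$ have the required properties.
\end{proof}

A section of $E$ is an equivariant function on the principal bundle $Q_j$. So $u\in\HH(E)$ has \emph{components} $\la u,e\ra$, for $e\in E$, in the ultraproduct of the spaces $L^2(Q_j)$. The component $\la u,e\ra$ vanishes exactly when the projection of $u$ to the submodule generated by $e$ does. In particular, a linear relation between components implies all its $H$-translates and can be differentiated. We may thus define
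$$L_a\la u,e\ra=\la\nabla u,a\otimes e\ra\quad(a\in V),\qquad L_Z\la u,e\ra=\la u,Ze\ra\quad(Z\in\fh).$$
These are the derivatives along the standard horizontal and vertical fields of $Q_j$, whose divergences are $O(\varepsilon_j)$. So the operators $L_A$, for $A\in\fg$, are skew-symmetric on components of differentiable elements. On components of twice differentiable elements they satisfy
$$[L_A,L_B]=L_{[A,B]} .$$
This is immediate if $A$ or $B$ lies in $\fh$. For $A,B\in V$ it is the Ricci identity, which passes to the limit by \eqref{eq-weakcurv} and Lemma \ref{lemma-smoothing}.

Fix a maximal abelian subspace $\fa\subset V$.

\begin{lemma}\label{lemma-cocycle}
There is a bilinear map $\Theta\colon\fa\times\fa\to V\otimes V\otimes\fm$, equivariant under the normalizer of $\fa$ in $H$, with the following property. If $\eta\in\HH(V\otimes\fm)$ is four times differentiable and solves the equation of Proposition \ref{prop-limit}\textup{(a)}, then
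\begin{equation}\label{eq-cobound}
\la\eta(a)c,b\ra=L_a\la\nabla\eta,\Theta(c,b)\ra\qquad\text{for all }a,b,c\in\fa .
\end{equation}
\end{lemma}

\begin{proof}
Let $v\in\fa$ be a unit vector on which all simple roots but one vanish. Its centralizer in $V$ is an orthogonal sum $\R v\oplus N$, where $N$ is the Lie triple system of a symmetric space without Euclidean factor. Thus $N\supset\fa\cap v^\perp$, $[[N,N],N]=N$, and $[N,N]$ annihilates $v$. For $u,w\in N$ the equation reads
\begin{equation}\label{eq-wall}
L_u\la\eta(v)v,w\ra=L_v\la\eta(u)v,w\ra .
\end{equation}

\textbf{Step 1:} \emph{the case $a=c=v$.} Let $u,u',w\in N$ and $Z=[u,u']$. Since $Zv=0$ and $L_v$ commutes with $L_u$ and $L_{u'}$, equation \eqref{eq-wall} gives
$$\la\eta(v)v,Zw\ra=[L_u,L_{u'}]\la\eta(v)v,w\ra=L_v\big(L_u\la\eta(u')v,w\ra-L_{u'}\la\eta(u)v,w\ra\big).$$
The expression in parentheses is a component of $\nabla\eta$, and the vectors $Zw$ span $N$. So there is a linear map $b\mapsto\Theta(v,b)$ on $\fa$, independent of $\eta$ and zero at $b=v$, such that $\theta_b=\la\nabla\eta,\Theta(v,b)\ra$ satisfies $\la\eta(v)v,b\ra=L_v\theta_b$.

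\textbf{Step 2:} \emph{the case $c=v$.} Put $h=\la\eta(a)v,b\ra-L_a\theta_b$. By \eqref{eq-wall} and Step 1,
$$L_vh=L_a\la\eta(v)v,b\ra-L_aL_v\theta_b=0.$$
We now use Mautner's argument. If $[v,A]=\lambda A$ with $\lambda\ne0$ real, then $L_vL_Ah=\lambda L_Ah$, and skew-symmetry forces $L_Ah=0$. Such elements $A$ generate a nonzero ideal, hence all of $\fg$. So $L_Ah=0$ for every $A\in\fg$, and $h$ is orthogonal to the range of every $L_A$. On the other hand $V\otimes\fm=\fh\cdot(V\otimes\fm)$ by Lemma \ref{lemma-algebra}, so $h$ is a sum of elements of these ranges. Thus $h=0$.

\textbf{Step 3:} \emph{the general case.} There is a basis of $\fa$ made of vectors $v$ as above. Extending $\Theta$ linearly in the first variable gives \eqref{eq-cobound}. The $H$-translates of this relation hold too, so we can average $\Theta$ over the normalizer of $\fa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-symmetric}]
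Suppose that $a_j>0$ for infinitely many $j$, and form the unit vector $\xi$. Let $f_0$ be a smooth $H$-invariant function on the sphere, with compact support in the set of regular vectors. For a regular unit vector $v\in\fa$ we have $(\fh v)^\perp=\fa$, so $\grad f_0(v)\in\fa$. The formula
$$\Psi(hv)=h\,\Theta(v,\grad f_0(v)),\qquad h\in H,$$
extended by zero, defines a smooth equivariant map $\Psi\colon S^{n-1}\to V\otimes V\otimes\fm$. Let $E$ be the module spanned by the coordinate functions of $\Psi$ and by $\fm\cdot f_0$.

Let $\eta$ be as in Lemma \ref{lemma-cocycle}, and define $f\in\HH(E)$ by $f(v)=\la\nabla\eta,\Psi(v)\ra$. For regular $v\in\fa$, equation \eqref{eq-cobound} with $a=c=v$ gives
$$s(\nabla f)(v)=\la\eta(v)v,\grad f_0(v)\ra=-s(\eta\cdot f_0)(v).$$
By equivariance $s(\nabla f+\eta\cdot f_0)=0$. Proposition \ref{prop-limit}(b) now yields $\Vert\xi\cdot f_0\Vert\le C\Vert\xi-\eta\Vert$, with $C$ independent of $\eta$. By Lemma \ref{lemma-casimir} we conclude that $\xi\cdot f_0=0$.

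The normalizer of $\fa$ acts on $\fa$ through a finite group. So at a generic $v\in\fa$ we can prescribe $\grad f_0(v)$ freely in $\fa\cap v^\perp$. It follows that the values of $\xi$ are orthogonal to $\Lambda^2\fa$ and to its $H$-translates. These span $\fm$ by Lemma \ref{lemma-algebra}. So $\xi=0$, a contradiction.

Hence $t_j$ is parallel for large $j$, and the holonomy group of $X_j$ is not transitive on the unit sphere. Also $X_j$ is irreducible for large $j$, because $Y$ is. By the Berger-Simons theorem \cite{Sim62}, $X_j$ is symmetric. There are only finitely many homothety classes of irreducible symmetric spaces of dimension $n$, so $X_j$ is eventually homothetic to its limit $Y$.
\end{proof}

\section{The proofs of Theorems \ref{theo-factors}, \ref{theo-rank} and \ref{theo-scale}}

\begin{proof}[Proof of Theorem \ref{theo-factors}]
(i) Splittings pass to limits. So for large $j$ the space $X_j$ has no Euclidean factor and has at most $k$ irreducible factors.

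The tensor of Lemma \ref{lemma-gluing}(b) determines an unordered orthogonal splitting of $TM_j$ into $k$ summands. Replacing $M_j$ by a finite cover, we can order them. Their projections have covariant derivatives tending to zero, so by Theorem \ref{theo-splitting} they are uniformly close to parallel projections. On $X_j$ the latter are sums of de Rham projections. Their pairwise products are therefore projections of small norm, hence zero. So $X_j$ has exactly $k$ factors.

(ii) Fix basepoints in the $X_j$. Along any convergent subsequence the $k$ factors subconverge to the de Rham factors of $Y$, which are cocompact. So we can number the factors in such a way that, for these basepoints, every limit of $X_j^i$ is isometric to $Y_i$. If $Y'$ is a limit of $X_j^i$ for other basepoints, then $Y'\times\prod_{l\ne i}Y_l$ is a limit of $X_j$, hence isometric to $Y$. By uniqueness of the de Rham decomposition, $Y'\cong Y_i$.

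Let $Y_i$ be symmetric of rank at least two. By Proposition \ref{prop-eberlein}, each $X_j^i$ covers a closed manifold or is symmetric. For the indices of the first kind we apply Theorem \ref{theo-symmetric}. For the others we use again the finiteness of the homothety classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-rank}]
By Proposition \ref{prop-eberlein} we may remove the Euclidean factors of $X_j$ and $Y$. What remains is an admissible sequence to which Theorem \ref{theo-factors}(ii) applies. For large $j$, the factor $X_j^i$ is symmetric of higher rank if and only if $Y_i$ is, and then they are homothetic. By \cite{Bal85,BS87} all other factors of $X_j$ and $Y$ have rank one. The rank is additive, so $\rk(X_j)=\rk(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-scale}]
In each case, counterexamples with $\varepsilon\to0$ would form an admissible sequence.

(i) Since $\textup{Isom}(Y)$ is cocompact, the sequence converges uniformly to $Y$. This contradicts Theorem \ref{theo-factors}.

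(ii) The tensors $\Ric_j-\lambda g_j$ tend to zero uniformly, where $\lambda$ is the Einstein constant of $Y$. The equation for the Ricci tensor in harmonic coordinates then shows that every limit is smooth and that the convergence is strong in $W^{2,p}_{\rm loc}$. So at each point of a limit the curvature tensor is linearly isometric to that of $Y$. A manifold with the curvature tensor of an irreducible symmetric space is locally isometric to it \cite{TV86}. Thus the sequence converges uniformly to $Y$, contradicting Theorem \ref{theo-symmetric}.

(iii) The inequality $\Ric\le-c$ passes to weak $W^{2,p}$ limits, so no limit has a Euclidean factor. This contradicts Theorem \ref{theo-splitting}.
\end{proof}

\begin{thebibliography}{Ebe82b}

\bibitem[Bal85]{Bal85} W.~Ballmann. Nonpositively curved manifolds of higher rank. \emph{Ann. of Math.} 122, 1985.

\bibitem[BE87]{BE87} W.~Ballmann and P.~Eberlein. Fundamental groups of manifolds of nonpositive curvature. \emph{J. Differential Geom.} 25, 1987.

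\bibitem[BGS85]{BGS85} W.~Ballmann, M.~Gromov and V.~Schroeder. \emph{Manifolds of nonpositive curvature}. Birkh\"auser, 1985.

\bibitem[BN93]{BN93} V.~Berestovskii and I.~Nikolaev. Multidimensional generalized Riemannian spaces. In \emph{Geometry IV}, Encyclopaedia Math. Sci. 70. Springer, 1993.

\bibitem[Ber66]{Ber66} M.~Berger. Trois remarques sur les vari\'et\'es riemanniennes \`a courbure positive. \emph{C. R. Acad. Sci. Paris} 263, 1966.

\bibitem[BH01]{BH01} G.~Bor and L.~Hern\'andez Lamoneda. Bochner formulae for orthogonal $G$-structures on compact manifolds. \emph{Differential Geom. Appl.} 15, 2001.

\bibitem[BS87]{BS87} K.~Burns and R.~Spatzier. Manifolds of nonpositive curvature and their buildings. \emph{Publ. Math. IH\'ES} 65, 1987.

\bibitem[Cav23]{Cav23} N.~Cavallucci. GH-convergence of CAT$(0)$-spaces: stability of the Euclidean factor. arXiv:2309.14762, 2023.

\bibitem[CLS26]{CLS26} N.~Cavallucci, A.~Lytchak and S.~Stadler. Rank rigidity for Hadamard spaces. arXiv:2612.31289, 2026.

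\bibitem[CS24]{CS24} N.~Cavallucci and A.~Sambusetti. Convergence and collapsing of CAT$(0)$-lattices. arXiv:2405.01595, 2024.

\bibitem[Ebe82a]{Ebe82a} P.~Eberlein. Isometry groups of simply connected manifolds of nonpositive curvature II. \emph{Acta Math.} 149, 1982.

\bibitem[Ebe82b]{Ebe82b} P.~Eberlein. A canonical form for compact nonpositively curved manifolds whose fundamental groups have nontrivial center. \emph{Math. Ann.} 260, 1982.

\bibitem[Ebe83]{Ebe83} P.~Eberlein. Euclidean de Rham factor of a lattice of nonpositive curvature. \emph{J. Differential Geom.} 18, 1983.

\bibitem[GW71]{GW71} D.~Gromoll and J.~Wolf. Some relations between the metric structure and the algebraic structure of the fundamental group in manifolds of nonpositive curvature. \emph{Bull. Amer. Math. Soc.} 77, 1971.

\bibitem[Gro92]{Gro92} M.~Gromov. Stability and pinching. In \emph{Seminari di Geometria}. Universit\`a di Bologna, 1992.

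\bibitem[GT87]{GT87} M.~Gromov and W.~Thurston. Pinching constants for hyperbolic manifolds. \emph{Invent. Math.} 89, 1987.

\bibitem[KS94]{KS94} A.~Katok and R.~Spatzier. First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity. \emph{Publ. Math. IH\'ES} 79, 1994.

\bibitem[Kos65]{Kos65} B.~Kostant. Eigenvalues of a Laplacian and commutative Lie subalgebras. \emph{Topology} 3, 1965.

\bibitem[LY72]{LY72} H.B.~Lawson and S.-T.~Yau. Compact manifolds of nonpositive curvature. \emph{J. Differential Geom.} 7, 1972.

\bibitem[MR81]{MR81} Min-Oo and E.~Ruh. Vanishing theorems and almost symmetric spaces of non-compact type. \emph{Math. Ann.} 257, 1981.

\bibitem[PSU15]{PSU15} G.~Paternain, M.~Salo and G.~Uhlmann. Invariant distributions, Beurling transforms and tensor tomography in higher dimensions. \emph{Math. Ann.} 363, 2015.

\bibitem[Pet16]{Pet16} P.~Petersen. \emph{Riemannian geometry}, third edition. Springer, 2016.

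\bibitem[Sim62]{Sim62} J.~Simons. On the transitivity of holonomy systems. \emph{Ann. of Math.} 76, 1962.

\bibitem[TV86]{TV86} F.~Tricerri and L.~Vanhecke. Vari\'et\'es riemanniennes dont le tenseur de courbure est celui d'un espace sym\'etrique riemannien irr\'eductible. \emph{C. R. Acad. Sci. Paris} 302, 1986.

\bibitem[Wal90]{Wal90} P.~Walczak. An integral formula for a Riemannian manifold with two orthogonal complementary distributions. \emph{Colloq. Math.} 58, 1990.

\end{thebibliography}

\end{document}
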